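\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\Visit}{\textsc{Visit}}

\title{A Min $st$-Cut Oracle for Planar Graphs with\\ Deterministic $O(n\log n)$ Preprocessing Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute a Gomory-Hu tree of an undirected $n$-vertex planar graph with non-negative real edge weights in $O(n\log n)$ time. The best previous bound was $O(n\log^3n)$. As a consequence, after $O(n\log n)$ preprocessing, the weight of a min $st$-cut can be returned in constant time from a structure of linear size. With $O(n\log n)$ space, the cut itself can be listed in time proportional to its size. By duality, a minimum cycle basis can be found implicitly in $O(n\log n)$ time, and explicitly in $O(n\log n+C)$ time, where $C$ is its size.

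The algorithm is deterministic. Unlike earlier near-linear planar algorithms, it does not need shortest paths or minimum cuts to be unique.
\end{abstract}

\section{Introduction}

The minimum cuts between all pairs of vertices of an undirected graph fit into one tree. In a planar graph, this tree also describes a minimum cycle basis of the dual. We show how to build it in $O(n\log n)$ time, deterministically, using only additions and comparisons on the weights. Throughout, the input is a simple undirected planar graph with $n\ge3$ vertices and non-negative real edge weights.

\subsubsection*{All-pairs minimum cut}

A \emph{Gomory-Hu tree}, or GH tree, is a weighted tree on the vertices of the graph with the following property: deleting any tree edge $uv$ leaves the two sides of a min $uv$-cut, and the edge has the weight of that cut. The lightest edge on the tree path from $s$ to $t$ then gives a min $st$-cut. Gomory and Hu~\cite{GH61} construct such a tree from $n-1$ minimum cuts.

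For planar graphs, Wulff-Nilsen~\cite{WN09} obtained $O(n^{3/2}\log n)$ time. Borradaile, Sankowski and Wulff-Nilsen~\cite{BSW15} gave the first near-linear bounds: $O(n\log^4n)$ with randomization and $O(n\log^6n)$ without. Borradaile, Eppstein, Nayyeri and Wulff-Nilsen~\cite{BENW16} lowered the randomized bound to $O(n\log^3n)$. Both near-linear algorithms need shortest paths in the dual to be unique. In general graphs, the problem is now solvable in almost-linear time for polynomially bounded integer weights~\cite{ALPS23}, and it reduces to polylogarithmically many maximum flows~\cite{Polylog26}. As far as we know, $O(n\log^3n)$ has remained the best bound for planar graphs.

\subsubsection*{Minimum cycle basis}

A \emph{minimum cycle basis} is a basis of the cycle space over $GF(2)$ of least total weight. Hartvigsen and Mardon~\cite[Corollary~2.2]{HM94} proved that, for a connected plane graph, the cuts of a GH tree of the dual are the cycles of such a basis. They computed one in $O(n^2\log n)$ time, and Amaldi et al.~\cite{AIJMR09} reduced this to $O(n^2)$. All the planar bounds above apply to the implicit representation of the basis by the tree.

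\paragraph{Techniques}
We keep the plan of~\cite{BSW15}: move up a separator hierarchy, so that at each piece every part of the partial solution has at most one pair left to separate. We charge a piece with $b$ boundary vertices only $O(b^2)$ time, whatever the size of its interior. Three ideas make this possible.

First, tables of boundary cut values can be glued in quadratic time, even when they also record the sides of two interior vertices (Sections~\ref{sec:zip} and~\ref{sec:pack}). A minimum cut is then one entry of a glued table, and no shortest-path search is needed. Second, each part of the partial solution inherits its own tables, and a cut is expanded by only one level of the hierarchy at a time (Sections~\ref{sec:contract} and~\ref{sec:visit}). The GH tree is assembled once, at the end (Section~\ref{sec:report}). Third, a tie-breaking rule that is local to each gluing keeps all the implicitly represented cuts from crossing (Section~\ref{sec:ties}).

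Our tables are dual to the dense distance graphs of Fakcharoenphol and Rao~\cite{FR06}. Restricting such a table to one side of a shortest path is an idea from~\cite{INSW11,LS11}, and paths with prescribed sides appear in~\cite{KR20}. The search in Section~\ref{sec:zip} adapts Knuth's speed-up of dynamic programming~\cite{Knuth71}. Najar and Zabokritskiy~\cite{NZ26} recently merged boundary distance tables in time quadratic in the boundary plus linear in the size of the piece, in order to compute shortest paths with negative weights in $O(n\log n)$ time. We therefore do not claim quadratic-time merging of ordinary distance tables as new. We need interior marks, control of ties and independence from the size of the piece, so we prove our version in full.

\subsection{Planar graphs and simplifying assumptions}\label{sec:defs}

For a vertex set $X$, let $\delta(X)$ be the set of edges with exactly one end in $X$, and let $w(X)$ be their total weight. We use the inequalities
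\begin{equation}\label{eq:sub}
w(X)+w(Y)\ge w(X\cap Y)+w(X\cup Y),\qquad
w(X)+w(Y)\ge w(X\setminus Y)+w(Y\setminus X).
\end{equation}
In a connected graph, $X$ is a \emph{bond} if $X$ and its complement are non-empty and connected. Equivalently, $\delta(X)$ is a minimal non-empty cut. In a plane graph, a bond is dual to a simple closed curve. If weights are positive, every min $st$-cut is a bond.

Embed and triangulate the input, and insert in each face a vertex adjacent to its three corners. Call the resulting triangulation $\Delta$. For each input vertex $v$, choose an edge of the first triangulation leaving $v$. In the triangle of $\Delta$ on its left, place a \emph{terminal} $t_v$, joined only to $v$. No triangle gets two terminals, and some triangle $\Delta_0$ gets none. Call the resulting graph $G$.

Give the edges $vt_v$ weight $M$, add $\varepsilon$ to the weight of each input edge, and give all other edges weight $\varepsilon^2$. Here $M$ is infinitely large and $\varepsilon$ is infinitesimal; that is, weights are short vectors compared lexicographically. All weights are now positive. A min $t_ut_v$-cut of $G$ cuts no edge of weight $M$. It restricts to a min $uv$-cut of the input, which is a bond if the input is connected. It therefore suffices to find a GH tree for the terminals of $G$.

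\subsection{The Gomory-Hu algorithm}

The algorithm maintains a tree whose nodes, which we call \emph{cells}, partition the vertices. The \emph{graph of a cell} is obtained from $G$ by contracting everything beyond each incident tree edge into one vertex. Its other vertices are \emph{real}. A step takes two terminals of one cell, finds a minimum cut between them in the graph of that cell, and splits the cell along it. The graphs of the two new cells arise by contracting one side of the cut or the other. For any choice of pairs and of minimum cuts, once every cell has one terminal, the tree is a GH tree for the terminals~\cite{GH61},~\cite[Section~15.4]{Schrijver03}.

Since all these cuts are bonds, the graphs of cells are plane and connected. The \emph{image} of a subgraph or vertex set of $G$ in a cell is what it becomes under the contractions, with loops deleted.

\begin{lemma}\label{lem:count}
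Run the algorithm on any graph, and let $Z$ be a set of its vertices. Consider cells none of which arose from another by splitting. Suppose that in each of them the image of $Z$ contains a real vertex or has at least three vertices. Then these images have $O(|Z|)$ vertices in total.
\end{lemma}
\begin{proof}
The cells are disjoint subtrees of the final tree. Let $T$ be the subtree spanned by the nodes that meet $Z$. Each of our cells contains a vertex of $Z$ or a branching node of $T$, so there are at most $2|Z|$ of them. The image in a cell consists of its own vertices of $Z$ and one vertex per edge of $T$ leaving it. The excesses over two of these numbers of edges sum to at most the number of leaves of $T$, which is at most $|Z|$.
\end{proof}

\subsection{Planar separators}

We use a hierarchy in which every boundary is connected, so that all its faces are disks. The hierarchy need not be balanced.

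\begin{definition}\label{def:hier}
A \emph{piece} $\Pi$ is a connected subgraph $\partial\Pi$ of $\Delta$ whose faces are labelled \emph{inner} or \emph{outer}. A \emph{hierarchy} is a rooted tree of pieces. The only outer face of the root is $\Delta_0$, and each piece has a \emph{frame} $\Phi(\Pi)$ of one of two kinds.
\begin{enumerate}
\item $\Pi$ is a childless \emph{triangle}: its only inner face is a face of $\Delta$, bounded by $\partial\Pi=\Phi(\Pi)$.
\item $\Pi$ has $O(1)$ children, possibly none. The frame is a connected subgraph of $\Delta$ containing $\partial\Pi$ and the boundaries of the children. Its faces are exactly the outer faces of $\Pi$ and the inner faces of the children, each occurring once.
\end{enumerate}
\end{definition}

\emph{Inside} and \emph{outside} $\Pi$ refer to its inner and outer faces. Section~\ref{sec:sep} proves the following.

\begin{theorem}\label{thm:hier}
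A hierarchy with $\sum_\Pi|\Phi(\Pi)|^2=O(n\log n)$ can be found in $O(n\log n)$ time.
\end{theorem}

\subsection{Blocks and their tables}

A \emph{block} is a connected plane graph with positive weights whose outer face is bounded by a simple cycle of length at least two. The vertices of this cycle are its \emph{corners} and the edges are its \emph{portals}. Up to two other vertices may be \emph{marks}.

A \emph{pattern} is a set $P$ of corners and marks whose corners are consecutive on the cycle. It may contain no corner or all of them. A vertex set \emph{has pattern} $P$ if its corners and marks are exactly those in $P$. Let $F(P)$ be the least weight of such a set, and call the sets attaining it \emph{optimal} for $P$. The function $F$ is the \emph{table} of the block. With $s$ corners it has $O(s^2)$ entries. It satisfies~\eqref{eq:sub} whenever the four arguments are patterns. The empty pattern and its complement are \emph{trivial}.

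Suppose the block has at most one mark. A pattern is \emph{simple} if all its optimal sets are bonds. A \emph{selection} assigns to each simple pattern $P$ an optimal set $X(P)$, so that
\[
X(P^c)=X(P)^c\qquad\text{and}\qquad P\subseteq Q\ \Longrightarrow\ X(P)\subseteq X(Q).
\]
In particular, disjoint patterns receive disjoint sets. Selections are never written out. They specify which of several tied cuts a table entry stands for.

\subsection{Networks}

Let $H$ be a connected loopless plane graph and let $S$ be a connected subgraph with at least one edge. Cutting the sphere along $S$ turns each face of $S$ into a block. Each edge of $S$ becomes two portals of half its weight. (To avoid division, double all weights at the start.) A \emph{network} for $H$ consists of the \emph{skeleton} $S$ and the tables of these blocks. The interiors of the blocks are not stored. In a \emph{disk network}, $H$ is itself a block, $S$ contains its outer cycle, and the outer face holds no block.

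The curve of a bond of $H$ crosses each skeleton edge at most once. In a disk network it may be an arc between two portals. The skeleton divides the curve into \emph{chords}, each of which is the curve of a bond of one block. A closed curve within a single block counts as one chord.

\begin{lemma}\label{lem:chords}
Consider a list of non-trivial patterns of blocks, each block having at most one mark. Suppose that, whichever optimal sets are chosen for them, their cuts are disjoint and together form the cut of a bond. Then the chosen sets give exactly the chords of that bond, and the patterns are simple.
\end{lemma}
\begin{proof}
A cut of a block that lies on the curve is a union of chords. It contains at most two portals, so it is a single chord and hence the cut of a bond.
\end{proof}

\subsection{Overview of the algorithm and analysis}

We run the Gomory-Hu algorithm, representing the graph of each cell by a network. At a piece $\Pi$, the skeleton is the image of the frame. In outline:
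\begin{quote}
For each child of $\Pi$ in turn, replace what lies outside the child by tables, and recursively separate the terminals inside the child.

After each child, a cell has at most two terminals from the children treated so far. If it has two, separate them.

Finally, replace what lies inside $\Pi$ by tables that remember the one remaining terminal as a mark.
\end{quote}
The basic operation is \emph{packing} a disk network into one block. Sections~\ref{sec:zip} and~\ref{sec:pack} prove:

\begin{theorem}\label{thm:pack}
Let $N$ be a disk network for a block $K$ with at most two marks, and let its skeleton have $v$ vertices and $e$ edges. The table of $K$ can be computed in $O(v^2+e)$ time.

Afterwards any pattern $P$ of $K$ can be \emph{traced}, in time linear in the output, to a list of non-trivial patterns of blocks of $N$. Whichever optimal sets are chosen for these, their cuts are disjoint and together form $\delta(X)$ for a set $X$ that is optimal for $P$.

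Moreover, $K$ has a corner $c$ such that, if $c\notin P$, every skeleton vertex of $X$ belongs to all optimal sets for $P$.
\end{theorem}

\noindent The last property is our tie-breaking rule. Section~\ref{sec:ties} shows that it suffices:

\begin{theorem}\label{thm:select}
Suppose that $K$ has at most one mark and that the blocks of $N$ have selections. Tracing the simple patterns of $K$ and choosing the selected sets defines a selection for $K$.
\end{theorem}

\noindent With these tools, Section~\ref{sec:visit} proves:

\begin{theorem}\label{thm:visit}
Given a hierarchy, the $n-1$ cuts of a run of the Gomory-Hu algorithm on $G$ can be found, as lists of table entries, in $O(\sum_\Pi|\Phi(\Pi)|^2)$ time.
\end{theorem}

\subsubsection*{Results}

By Theorem~\ref{thm:hier}, this takes $O(n\log n)$ time. Section~\ref{sec:report} turns the lists into a tree within the same bound, and derives the following. All three results are deterministic.

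\begin{theorem}\label{thm:main}
A Gomory-Hu tree of an undirected $n$-vertex planar graph with non-negative real edge weights can be computed in $O(n\log n)$ time.
\end{theorem}

\begin{theorem}\label{thm:oracle}
In $O(n\log n)$ time one can build a structure of size $O(n)$ that returns the weight of a min $st$-cut in constant time. With $O(n\log n)$ space, it also lists the $k$ edges of such a cut in $O(k+1)$ time.
\end{theorem}

\begin{theorem}\label{thm:mcb}
A minimum cycle basis of such a graph can be computed implicitly in $O(n\log n)$ time, and explicitly in $O(n\log n+C)$ time, where $C$ is the total size of its cycles.
\end{theorem}

A single min $st$-cut can be found in $O(n\log\log n)$ time~\cite{INSW11}. We do not match that bound for all pairs, and we do not prove that it cannot be matched. Our tables alone can have $\Theta(n\log n)$ entries, so a faster algorithm would have to avoid writing them down.

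\section{Gluing along a seam}\label{sec:zip}

This section treats the main step of Theorem~\ref{thm:pack}: closing a block like a zipper.

Let $K_0$ be a block with portals $1,\dots,s$ in cyclic order. Let $c_x$ be the corner between portals $x$ and $x+1$, with $c_0=c_s$. Fix $t$ with $s-2t\ge2$. For $j=1,\dots,t$, form $K_j$ from $K_{j-1}$ by identifying $c_j$ with $c_{s-j}$. This glues portals $j$ and $s+1-j$ and makes $u_j=c_{j-1}$ an interior vertex. We allow zero weights here, provided that in each $K_j$ every non-empty set containing no corner has positive weight.

For $j+1\le x\le y\le s-j$ and a set $\tau$ of marks, write $[x,y;\tau]$ for the pattern $\{c_x,\dots,c_{y-1}\}\cup\tau$ of $K_j$. When $x=y$ we also write $[\emptyset;\tau]$. These are all the patterns that avoid $c_j$.

For a sign $\sigma\in\{+1,-1\}$, give a set $X$ of $K_j$ the lexicographic \emph{cost}
\[
\bigl(w(X),\ \sigma\,|X\cap\{u_1,\dots,u_j\}|\bigr).
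\]
Let $F_j^\sigma[x,y;\tau]$ be the least cost of a set with that pattern. Cost satisfies the first inequality in~\eqref{eq:sub}. Hence the union and intersection of two minimizers are minimizers, and so all minimizers contain the same vertices $u_k$. Let $\tp_j^\sigma[x,y;\tau]$ be the largest such $k$, or $0$ if there is none.

\begin{lemma}\label{lem:mono}
Fix $\sigma$ and $\tau$.
\begin{enumerate}
\item If $x'\le x\le y\le y'$, then $\tp_j^\sigma[x,y;\tau]\le\tp_j^\sigma[x',y';\tau]$.
\item If $\tp_j^\sigma[x,y;\tau]\le i\le j$, then $\tp_i^\sigma[x,y;\tau]=\tp_j^\sigma[x,y;\tau]$.
\end{enumerate}
\end{lemma}
\begin{proof}
For part~1, take minimizers $X$ and $X'$ for the two patterns. Then $X\cap X'$ has the first pattern and $X\cup X'$ has the second, so $X\cap X'$ is also a minimizer. For part~2, the sets of $K_i$ with this pattern are exactly those of $K_j$ that avoid $u_{i+1},\dots,u_j$, and their costs agree.
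\end{proof}

\begin{lemma}\label{lem:rec}
For $x<y$, the value $F_j^\sigma[x,y;\tau]$ is the least of the following terms:
\begin{enumerate}
\item[(i)] $F_0^\sigma[x,y;\tau]$;
\item[(ii)] $F_j^\sigma[x,y;\tau\setminus\rho]+F_j^\sigma[\emptyset;\rho]$, for $\emptyset\ne\rho\subseteq\tau$;
\item[(iii)] $(0,\sigma k)+F_{k-1}^{-\sigma}[k,x;\rho]+F_{k-1}^{-\sigma}[y,s+1-k;\rho']$, for $1\le k\le j$, where $\rho,\rho'$ partition the marks outside $\tau$.
\end{enumerate}
In (iii), only $k=\tp_j^\sigma[x,y;\tau]$ is needed. In any term attaining the minimum, any minimizers of the summands have cuts that share no edge of positive weight, and they combine to a minimizer.
\end{lemma}
\begin{proof}
Each term describes a set with the required pattern. In (ii) it is the union of two sets, and in (iii) it is the complement in $K_{k-1}$ of such a union. The two sets share no corner. By~\eqref{eq:sub} and positivity, the weight of the result is at most the first coordinate of the term. Equality holds only if the two sets are disjoint and no edge of positive weight joins them. In that case the second coordinate is exact too. So no term is too small, and the last assertion holds.

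Conversely, let $X$ be a minimizer with top index $k$. If $k=0$, term (i) applies. Otherwise view $X$ in $K_{k-1}$. Around the boundary we meet $u_k\in X$, the corners $c_k,\dots,c_{x-1}$ outside $X$, the corners $c_x,\dots,c_{y-1}$ in $X$, and the corners $c_y,\dots,c_{s-k}$ outside $X$. By planarity, one of two cases occurs.

In the first case, the component of $X$ containing $u_k$ has no other corner. It must contain a mark, since otherwise removing it would lower the weight. Splitting it off gives a term (ii).

In the second case, $c_k$ and $c_y$ lie in different components of the complement of $X$. The component of $c_k$ and the rest of the complement give a term (iii).
\end{proof}

For patterns without corners, we distinguish whether the set contains $u_j$:
\begin{equation}\label{eq:loop}
F_j^\sigma[\emptyset;\tau]=\min\bigl\{F_{j-1}^\sigma[\emptyset;\tau],\ (0,\sigma j)+F_{j-1}^{-\sigma}[j,s+1-j;\tau^c]\bigr\}.
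\end{equation}
In both recurrences, the winning term also determines the top index.

\begin{lemma}\label{lem:zip}
Given the table of $K_0$, all values $F_t^\sigma$ can be computed in $O(s^2)$ time.
\end{lemma}
\begin{proof}
We evaluate each pair $x<y$ at only one time, $j(x,y)=\min\{x-1,s-y,t\}$. This covers the table of $K_t$ and every entry used in (iii) and~\eqref{eq:loop}. For each $j$ in increasing order, we evaluate~\eqref{eq:loop} and then the pairs of time $j$, taking smaller sets $\tau$ first. It remains to limit the indices $k$ tried in (iii).

Fix $\sigma$ and $\tau$ and omit them from the notation. Consider the pairs with $x+y\le s+1$; the others are treated symmetrically. Here $j=j(x,y)=\min\{x-1,t\}$, and we process pairs in lexicographic order. Thus $\ell=\tp_j[x,y-1]$ is known when we reach $(x,y)$.

Keep a stack of indices for each value of $x+y$. At $(x,y)$, push onto its stack, in increasing order, the indices up to $j$ that have never been on it. Try every $k\ge\ell$ on the stack, and then pop all those with $k>\ell$.

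By Lemma~\ref{lem:mono}(1), the top index of $(x,y)$ is at least $\ell$. We claim that a popped index $k$ is never needed later. A later pair $(x',y')$ with the same sum has $x'>x$ and $y'\le y-1$. If its top index were $k\le j$, the two parts of Lemma~\ref{lem:mono} would give
\[
k=\tp_j[x',y']\le\tp_j[x,y-1]=\ell,
\]
a contradiction.

Each pair tries at most one index that it does not pop, and each of the $O(s)$ stacks receives at most $t$ indices. The total time is $O(s^2)$.
\end{proof}

\section{Packing a network}\label{sec:pack}

We prove Theorem~\ref{thm:pack} by reducing a disk network to a single seam. When two blocks are glued along just one portal, all their corners stay on the boundary. A pattern of the union then induces a pattern on each, and its value is the sum of the two values.

\paragraph{Removing parallel edges}
As long as two inner faces of length two share an edge, glue their blocks. This takes $O(e)$ time in total. Every remaining edge borders the outer face or a face of length at least three. By Euler's formula, $O(v)$ edges remain.

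\paragraph{Gluing along a tree}
Take a spanning tree of the inner faces in the dual, and attach the blocks one at a time across its edges. Attaching an unmarked block does not change the entries between two old portals, and at most two blocks are marked. So we obtain the table of the resulting block $A$ in $O(v^2)$ time.

\paragraph{Closing the remaining edges}
Fix a portal $f$ of $K$. The skeleton edges not yet glued, other than $f$, form a spanning tree $T$ of the skeleton. The boundary of $A$ without $f$ is a walk $a_0,\dots,a_m$ along $T$. Returning to $a_0$ along the outside of the outer cycle completes an Euler tour of $T$.

Let $B$ be a polygon with one corner for each vertex occurrence in this tour, and with portals of weight zero. Join successive occurrences of each vertex by a \emph{heavy} edge, whose weight exceeds the total weight of $G$. Occurrences of two vertices never interleave in an Euler tour of a tree, so $B$ is plane. It has no interior vertices, and its table is found in $O(v^2)$ time by counting heavy edges.

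Glue $A$ to $B$ along the portal $a_0a_1$. Then close the rest of $a_0,\dots,a_m$ by Lemma~\ref{lem:zip}, in $O(v^2)$ time. The positivity condition holds because every interior vertex lies in $A$, which is connected by positive edges. The result has one corner for each corner of $K$. No optimal set cuts a heavy edge, so its optimal sets and table are those of $K$.

Let $c=a_m$. For patterns avoiding $c$ we use the sign $\sigma=+1$, and we treat the others by complementation. Every skeleton vertex is a corner or has a copy among the $u_k$. Optimal sets are closed under intersection, so one with the fewest vertices $u_k$ has the minimality property in the theorem.

\paragraph{Tracing}
Each computed entry was derived from at most two earlier entries. We record these relations in an acyclic \emph{derivation graph}, with one node for each entry and one for its complement. Children are oriented so that the edges leaving their sets are the edges leaving the set of the parent. We omit trivial patterns and entries of $B$, and bypass nodes with one child. Tracing an entry means listing the entries of blocks of $N$ below it, which takes time linear in their number. The required disjointness and optimality follow by induction from Lemma~\ref{lem:rec}. This proves Theorem~\ref{thm:pack}.

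\section{Contracting and unpacking blocks}\label{sec:contract}

We now show that splitting a cell requires no gluing. In this section, blocks have selections and at most one mark, called $p$.

\begin{lemma}\label{lem:simple}
In an unmarked block, every non-trivial pattern is simple. In a marked block, $\{p\}$ is simple, and a pattern $P$ with some but not all corners is simple if and only if
\[
F(P)<F(P\triangle\{p\})+F(\{p\}).
\]
\end{lemma}
\begin{proof}
Let $X$ be optimal for a non-trivial pattern. The corners on either side of $X$ are connected along the boundary. A component $L$ of $X$ or of its complement that has no corner must contain $p$, since otherwise $X\triangle L$ would be lighter. This proves the first two claims. It also shows that if $X$ is optimal for $P$ and is not a bond, then $w(X)=w(X\triangle L)+w(L)$ for such an $L$, so the strict inequality fails.

Conversely, suppose the inequality fails. Take optimal sets for $P\triangle\{p\}$ and $\{p\}$. Their symmetric difference is optimal for $P$, and its cut is the disjoint union of two non-empty cuts. So it is not a bond.
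\end{proof}

Let $P$ be a simple pattern of $K$ with some but not all corners, and let $Y=X(P)$. Contracting $Y$ into one corner gives a block $K/Y$, which is unmarked if $p\in P$. We identify its patterns with the patterns of $K$ that contain $P$ or avoid $P$.

\begin{lemma}\label{lem:contract}
Under this identification, $K/Y$ has the same table values and the same simple patterns as $K$, and it inherits the selection. The same holds for $P=\{p\}$, with the contracted vertex as the mark.
\end{lemma}
\begin{proof}
By complementation, consider a pattern $Q\supseteq P$. If $X$ is optimal for $Q$, then $X\cap Y$ has pattern $P$, so by~\eqref{eq:sub} the set $X\cup Y$ is optimal too. Thus the values agree.

If neither block has a mark, or both do, Lemma~\ref{lem:simple} shows that the simple patterns agree. Otherwise $p\in P$, and we must show that every non-trivial $Q\supseteq P$ is simple in $K$. Since
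\[
F(Q\setminus\{p\})+F(P)\ge F(Q)+F(P\setminus\{p\}),
\]
the inequality of Lemma~\ref{lem:simple} for $P$ implies the one for $Q$. Finally, $X(Q)\supseteq Y$, so $X(Q)$ is a set of $K/Y$.
\end{proof}

A block obtained from $K$ by repeatedly contracting selected sets into corners is \emph{derived} from $K$. We store a pointer to the table of $K$, the surviving portals, which corners are contracted, and which corner, if any, absorbed the mark. Its entries are then available in constant time.

\begin{lemma}\label{lem:empty}
If a block derived from an unmarked block has just two corners, both formed by these contractions, then it has no other vertex.
\end{lemma}
\begin{proof}
The two contracted patterns are complementary, and hence so are their selected sets.
\end{proof}

\begin{lemma}\label{lem:forget}
We can \emph{forget} the mark of a block with $s$ corners, obtaining an unmarked table and a selection, in $O(s^2)$ time.
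\end{lemma}
\begin{proof}
Fix a corner $c$. For a non-empty run $I$ of corners avoiding $c$, use the pattern $I\cup\{p\}$ if $F(I\cup\{p\})<F(I)$, and use $I$ otherwise. This pattern is simple by Lemma~\ref{lem:simple}. Runs containing $c$ are treated by complementation.

By the first inequality in~\eqref{eq:sub}, if $I\subseteq J$ and $I$ receives $p$, then so does $J$. By the second, two disjoint runs do not both receive $p$. Hence inclusions are preserved.
\end{proof}

We regard forgetting as a packing in which each entry traces to a single entry. The next lemma lets us \emph{unpack} a block after parts of it have been contracted.

\begin{lemma}\label{lem:unpack}
Let $K$ be an unmarked block packed from $N$, and let $K'$ be derived from $K$. The network obtained from $N$ by the same contractions can be built in time linear in the size of its skeleton. Its blocks are derived from those of $N$.

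In the same time we can contract either side of a bond that crosses the skeleton of a network, if its chords are given as selected sets.
\end{lemma}
\begin{proof}
Trace the pattern of each contracted corner of $K'$. By Lemma~\ref{lem:chords} and Theorem~\ref{thm:select}, this gives the chords of the contracted sets, and they are selected sets. Every skeleton edge they cross survives, and it is crossed by at most two of these disjoint sets. So the number of chords is linear in the size of the result.

Each new block is a region of an old block, with the far side of each bounding chord contracted. Lemma~\ref{lem:contract} therefore applies. To list the portals of a new block, walk around the old one, and jump along a chord whenever the next corner is in a contracted set. A search across surviving portals finds all the new blocks, in constant time per portal. The second statement uses the same walk.
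\end{proof}

\section{Separating the terminals of a piece}\label{sec:visit}

In this section we prove Theorem~\ref{thm:visit}.

Each inner face of a piece is a block of $G$. We call its unmarked version a \emph{plain} block, and compute all plain blocks bottom-up. For a triangle, mark its terminal if it has one. Each pattern then belongs to exactly one set, which gives the table and the selection, and we forget the mark. For any other piece, pack each inner face from the plain blocks of the children.

We use one estimate repeatedly. In a network whose skeleton has $v$ vertices and $e$ edges, all the faces of a connected subgraph of the skeleton can be packed in $O(v^2+e)$ total time. Indeed, by Euler's formula, the faces of length at least three have total length $O(v)$, and there are at most $e$ other faces. In particular, the plain blocks take $O(\sum_\Pi|\Phi(\Pi)|^2)$ time.

\subsection{Separating two marks}\label{sec:two}

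Suppose the network of a cell has two marks $p,q$, which are terminals lying in different blocks. Open one skeleton edge into a face of length two and pack the resulting disk network. The least of the four entries that contain $p$ but not $q$ is the weight of a min $pq$-cut in the graph of the cell.

Trace this entry. Every choice of optimal sets gives a minimum cut, and hence a bond. By Lemma~\ref{lem:chords} the traced patterns are simple. We take their selected sets as the cut, and record the list.

If the cut crosses the skeleton, Lemma~\ref{lem:unpack} gives the networks of the two new cells. Otherwise it is the selected set around the mark of one block. We discard the cell inside it. For the other cell, we contract that set by Lemma~\ref{lem:contract} and forget the mark. The total time is $O(v^2+e)$.

\subsection{The recursion}

The procedure $\Visit(\Pi,R)$ receives a cell $R$ with a network whose skeleton is the image of $\partial\Pi$. No block is marked, and the blocks inside $\Pi$ are derived from plain blocks of $\Pi$.

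\begin{enumerate}
\item Unpack the blocks inside $\Pi$, so that the skeleton is the image of $\Phi(\Pi)$. If $\Pi$ is a triangle, this just restores its mark, when the terminal lies in $R$. Set $\mathcal C=\{R\}$.
\item For each child $\Pi_i$ in turn:
\begin{enumerate}
\item Take each $R'\in\mathcal C$ in which the image of $\partial\Pi_i$ contains a real vertex or has at least three vertices. Forget its mark, if it has one. Pack each face of that image that lies outside $\Pi_i$, and call $\Visit(\Pi_i,R')$. In each returned cell, undo this packing and forgetting by Lemma~\ref{lem:unpack}. Replace $R'$ in $\mathcal C$ by the returned cells.
\item Split each cell of $\mathcal C$ that has two marks, as in Section~\ref{sec:two}.
\end{enumerate}
\item Discard each cell of $\mathcal C$ in which the image of $\partial\Pi$ has at most two vertices, all formed by contractions made during this call. In every other cell, pack each face of that image that lies inside $\Pi$, keeping the mark. Return these cells.
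\end{enumerate}

\begin{lemma}\label{lem:correct}
$\Visit(\Pi,R)$ performs steps of the Gomory-Hu algorithm until no cell arising from $R$ has two terminals inside $\Pi$. A cell that is not returned has no terminal outside $\Pi$. In a returned cell, the blocks outside $\Pi$ are derived from those of the input, and the terminal inside $\Pi$, if any, is the only mark.
\end{lemma}
\begin{proof}
We use induction on the hierarchy. Triangles are immediate. For other pieces, we claim that after child $\Pi_i$ every cell of $\mathcal C$ has the following properties. It has at most one terminal inside $\Pi_1,\dots,\Pi_i$, and this terminal is its only mark. Its blocks inside later children are derived from their plain blocks. Its blocks outside $\Pi$ are derived from those of the input.

All blocks have selections, by Theorem~\ref{thm:select} and Section~\ref{sec:contract}. Every cut is made of selected sets, so the statements about derived blocks are preserved.

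Consider a cell skipped in step 2(a). If the image of $\partial\Pi_i$ is a single vertex, the cell has no block inside $\Pi_i$. Otherwise the image has two vertices, both contracted, and Lemma~\ref{lem:empty} shows that the blocks inside $\Pi_i$ have no interior vertices. Either way, the cell has no terminal inside $\Pi_i$.

For the other cells, the recursive call leaves at most one terminal inside $\Pi_i$ and marks it. Unpacking restores the earlier mark in the cell that contains it. Step 2(b) then separates the two marks by a minimum cut of the graph of the cell. This proves the claim.

A cell discarded in a recursive call or in step 2(b) has no terminal outside $\Pi$. A cell discarded in step 3 has no block outside $\Pi$, or only blocks to which Lemma~\ref{lem:empty} applies. So it has no such terminal either.
\end{proof}

We call $\Visit$ on the root with the cell $V(G)$. Since $\Delta_0$ contains no terminal, every cell ends with exactly one.

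\subsubsection*{Running time}

Fix a piece $\Pi$ and let $b=|\Phi(\Pi)|$. In a call at $\Pi$, every skeleton has $O(b)$ vertices and edges. An operation on a cell with $v$ skeleton vertices therefore costs $O(v^2+b)=O(vb)$.

Suppose the skeleton has $v_0$ vertices after step 1. We claim that the cells of $\mathcal C$ always have $O(v_0)$ skeleton vertices in total. To see this, view a recursive call on $R'$ as a run of the Gomory-Hu algorithm on the graph of $R'$. Let $Z$ be the vertex set of the image of $\Phi(\Pi)$ in $R'$. By the rule in step 3, the returned cells satisfy the hypothesis of Lemma~\ref{lem:count}. So step 2(a) increases the total by at most a constant factor. The same is clearly true of step 2(b), and there are $O(1)$ children. Hence the call takes $O(v_0b)$ time, apart from its recursive calls.

Among the cells on which $\Visit$ is called at $\Pi$, none arose from another. By the test in step 2(a), Lemma~\ref{lem:count} applies to them with $Z=V(\Phi(\Pi))$, and it gives $\sum v_0=O(b)$. All calls at $\Pi$ together thus take $O(b^2)$ time. This proves Theorem~\ref{thm:visit}.

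\section{Building the tree and reporting min cuts}\label{sec:report}

Combine the derivation graphs of all the packings, and add a chain of nodes for each recorded cut. The result is an acyclic graph of size $O(n\log n)$ whose sinks are patterns of triangles. We keep only the nodes reachable from a cut, in either orientation. Each of them stands for a set of directed half-edges, namely the disjoint union of the sets of its children. The node of a cut side $X$ stands for both halves of every edge leaving $X$.

\subsection{Building the tree}

Fix a terminal $o$, and represent each cut by its side avoiding $o$. These sides form a laminar family of connected sets.

Route one unit of flow from every vertex to $o$ along a spanning tree. The net flow out of a set $X$ is $|X|$ if $o\notin X$, and $-|X^c|$ otherwise. One bottom-up pass over the derivation graph evaluates this flow for all the cuts. For each cut we thus learn its side avoiding $o$, the size of that side, and which of the two terminals defining the cut lies in it.

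Add $V(G)$ and all singletons to the family, and view it as a tree under inclusion. For a directed edge $uv$, let $L(uv)$ be the largest member that contains $u$ but not $v$. One top-down pass finds all of these, by passing to each node the largest side that reaches it; if no side reaches $uv$, then $L(uv)=\{u\}$. The members $L(uv)$ and $L(vu)$ are siblings. Since every member is connected, the components of the graph formed by these pairs are exactly the classes of siblings.

To match the classes to their parents, process the sides in order of size, keeping the maximal processed members in a union-find structure. When we reach $X$, the member containing its known terminal is a child of $X$. This identifies the class of children of $X$, which we then merge.

The singleton children of a member form a cell, and so include exactly one terminal. For each side, join the terminal of its cell to the terminal of its parent's cell. This is the GH tree. The time is $O(n\log n)$, which proves Theorem~\ref{thm:main}.

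\subsection{Answering queries}

After sorting the tree edges by weight, build the Cartesian tree of the GH tree and preprocess it for lowest common ancestors. This takes linear time and space, and returns the lightest edge on any tree path in constant time~\cite{DLW14}.

To list cuts, delete from the derivation graph the nodes whose sets contain no input edge, and bypass the nodes left with one child. A cut with $k$ input edges then unfolds into a binary tree of size $O(k+1)$. This proves Theorem~\ref{thm:oracle}.

For Theorem~\ref{thm:mcb}, apply the algorithm to the dual of each connected component, after deleting loops and merging parallel edges. Duals with fewer than three vertices are trivial. By Section~\ref{sec:defs} the cuts are bonds, and by~\cite[Corollary~2.2]{HM94} the corresponding cycles form a minimum cycle basis. Listing them takes $O(C)$ time.

\section{Constructing the hierarchy}\label{sec:sep}

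We prove Theorem~\ref{thm:hier}. We start from a standard recursive subdivision with few holes, as in~\cite{FR06,KMS13,BSW15}, and rearrange it around its holes.

We use Miller's theorem~\cite{Miller86} in the following form. Take a 2-connected plane graph with $m$ vertices and faces of bounded size, with face weights none of which exceeds $2/3$ of the total. In linear time one can find a simple cycle of length $O(\sqrt m)$ with at most $2/3$ of the weight on each side.

\subsection{Splitting into parts}

A \emph{part} is a connected subgraph of $\Delta$. Some of its faces are triangles of $\Delta$ that it \emph{owns}, and the others are \emph{holes}. Let $t$ be the number of owned triangles and $\beta$ the total length of the holes. We start with $\Delta$, which has no holes. A part with $t\le1$ is final.

To split a part, put a center in each hole, and join it by a path of length two to every vertex occurrence on the boundary of that hole. The graph is now simple and 2-connected, with faces of size at most five. Miller's theorem gives a cycle $\Gamma$ of length $O(\sqrt{t+\beta})$. A hole is \emph{crossed} if $\Gamma$ passes through its center.

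The edges of the part on or inside $\Gamma$ form a new part $P_1$. It is connected, because a path through a center can be rerouted along the boundary of that hole on the same side of $\Gamma$. It inherits the triangles and uncrossed holes inside $\Gamma$. It has one new hole $h_1$, containing the outside of $\Gamma$ and all crossed holes. Define $P_2$ and $h_2$ symmetrically.

We work in rounds of three successive splits. The first weights the owned triangles equally. The second weights the faces within holes equally. The third gives each hole the same total weight, spread evenly over its faces. A round takes a part with $h$ holes to non-final parts with at most $\frac23(h+2)+1$ holes, so the number of holes stays bounded. It also shrinks $t$ by a factor of $2/3$, so there are $O(\log n)$ rounds.

Let $r=\sqrt{t+\beta}$. The non-final parts that one round produces from a given part satisfy $\beta_i\le\frac23\beta+O(r)$ and $\sum_i\beta_i\le\beta+O(r)$. Hence
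\[
\sum_i\beta_i^2\le\tfrac23\beta^2+O(\beta r+r^2)\le\tfrac34\beta^2+O(t).
\]
By induction, $\sum\beta^2=O(n)$ at the start of every round. Intermediate and final parts increase this by only a constant factor. Over all parts we get $\sum(\beta^2+t+1)=O(n\log n)$, which also bounds the construction time.

\subsection{From parts to pieces}

We maintain an unrooted tree with one node for each current part and one edge for each hole ever created. The edge of a hole $h$ carries the boundary graph $\partial h$. From the end at which $h$ is a hole, we \emph{see} the face $h$ along this edge. From the other end we see all the other faces of $\partial h$.

When a part is split, replace its node by a path $P_1,J,P_2$ whose edges are those of $h_1$ and $h_2$. Attach the edge of each crossed hole to $J$, and that of each uncrossed hole to the part inheriting it.

The frame of $J$ consists of the edges of the part on $\Gamma$ together with the boundaries of the crossed holes. It is connected. Its edges on or inside $\Gamma$ form $\partial h_1$, and those on or outside $\Gamma$ form $\partial h_2$. Its faces are therefore the crossed holes, the faces of $\partial h_1$ other than $h_1$, and the faces of $\partial h_2$ other than $h_2$. These are exactly the faces seen from $J$.

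The frame of a final part is the part itself. If it owns a triangle, attach a leaf along an edge on which the part sees that triangle. Now every node has bounded degree, and the faces seen from a node with a frame are the faces of that frame, each seen once.

Root the tree at the leaf of $\Delta_0$. Each tree edge defines a piece, whose inner faces are those seen from its upper end and whose frame is that of its lower end. An edge above a triangle leaf gives a triangle. Definition~\ref{def:hier} is satisfied. A frame has size $O(\beta+\sqrt t+1)$ for the part that produced it, so $\sum_\Pi|\Phi(\Pi)|^2=O(n\log n)$.

\section{Breaking ties consistently}\label{sec:ties}

It remains to prove Theorem~\ref{thm:select}. The rule in Theorem~\ref{thm:pack} controls only skeleton vertices. We show that this also controls the chords, and then that the selections of the smaller blocks control all other vertices.

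\begin{lemma}\label{lem:same}
Let $X'\subseteq X$ be bonds of $K$ with the same non-trivial pattern and the same skeleton vertices. Then their chords have the same patterns.
\end{lemma}
\begin{proof}
Draw the two curves disjointly. Between them lies a strip or an annulus, which contains neither a skeleton vertex nor the mark. Each skeleton edge either misses this region or crosses it from side to side.

If no edge crosses it, both curves lie in one block and surround its mark. Otherwise the skeleton divides the region into quadrilaterals. Each is bounded by one chord of each curve, and these two chords have the same portals and have the mark on the same side.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:select}]
By Lemma~\ref{lem:chords}, a simple pattern $P$ of $K$ traces to simple patterns. Their selected sets therefore define an optimal set $X(P)$, and complements are respected by construction.

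Let $P\subseteq Q$ be simple, and put $X=X(P)$ and $Y=X(Q)$. We must show that $X\subseteq Y$. Replacing $(P,Q)$ by $(Q^c,P^c)$ if necessary, assume $c\notin P$.

By~\eqref{eq:sub}, the sets $X'=X\cap Y$ and $Y'=X\cup Y$ are optimal for $P$ and $Q$, so they are bonds. By the minimality in Theorem~\ref{thm:pack}, every skeleton vertex of $X$ lies in $X'$. Thus $X'$ has the same skeleton vertices as $X$, and $Y'$ has the same as $Y$. By Lemma~\ref{lem:same}, the chords of $X'$ have the same patterns as those of $X$, and likewise for $Y'$ and $Y$.

Suppose that some vertex $z$ of a block $B$ of $N$ lies in $X\setminus Y$. Let $U$ and $W$ be the components of $B\cap X$ and of $B\setminus Y$ that contain $z$. Every region into which a bond's chords divide $B$ contains a corner or the mark, so choose such vertices $a\in U$ and $a'\in W$. Let $U'$ be the component of $B\cap X'$ containing $a$, and let $W'$ be the component of $B\setminus Y'$ containing $a'$. These two are disjoint, since $X'\subseteq Y'$.

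Being connected, $W'$ lies beyond one of the chords that bound $U'$. The side of that chord containing $U'$ is connected and avoids $W'$, so it lies beyond one of the chords that bound $W'$. We obtain a chord of $X'$ and a chord of $Y'$ with disjoint sides, whose patterns are $P_1\ni a$ and $P_2\ni a'$.

These are also the patterns of a chord of $X$ and a chord of $Y$. The sets selected for them in $B$ therefore contain $U$ and $W$, respectively. But $P_1$ and $P_2$ are disjoint, so their selected sets are disjoint. This contradicts $z\in U\cap W$.
\end{proof}

\end{document}
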